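\documentclass[12pt]{article}

\usepackage{amsfonts,amsmath}
\usepackage{latexsym}

\title{Optimal stability of the Blaschke-Santal\'o and the Pr\'ekopa-Leindler inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\proof}{\noindent{\it Proof: }}
\newcommand{\proofbox}{\mbox{ $\Box$}\\}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\df}{def}

\newtheorem{lemma}{LEMMA}[section]
\newtheorem{theo}[lemma]{THEOREM}
\newtheorem{coro}[lemma]{COROLLARY}

\begin{document}

\maketitle

\begin{abstract}
If the volume product of a convex body in $\R^n$ is within a factor $1+\varepsilon$ of the maximum, then its relative volume difference from an ellipsoid is at most $C\sqrt{\varepsilon}$, where $C$ is an absolute constant. The optimal order of its Banach-Mazur distance from the ball is determined for every $n\geq 2$. For the Pr\'ekopa-Leindler inequality with a log-concave middle function we obtain the error term $C\sqrt{n\varepsilon}$, which is optimal both in $\varepsilon$ and in $n$. No symmetry is assumed.
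\end{abstract}

\section{The problem}

We ask how far from an extremizer one can be if equality almost holds in one of the following two inequalities. The first goes back to A. Pr\'ekopa \cite{Pre} and L. Leindler \cite{Lei}. Integrals are over the whole space unless indicated otherwise.

\begin{theo}[Pr\'ekopa-Leindler]
Let $\lambda\in(0,1)$. If the integrable functions $m,f,g:\R^n\to[0,\infty)$ satisfy
\begin{equation}
\label{PLcond}
m((1-\lambda)x+\lambda y)\geq f(x)^{1-\lambda}g(y)^\lambda
\quad\mbox{for $x,y\in\R^n$},
\end{equation}
then $\int m\geq(\int f)^{1-\lambda}(\int g)^\lambda$.
\end{theo}

The second is the functional form of the Blaschke-Santal\'o inequality, due to K.M. Ball \cite{Bal} for even functions, and to S. Artstein-Avidan, B. Klartag, V.D. Milman \cite{AKM} and J. Lehec \cite{Leh} in general. A function or a measure is called centered if its barycenter exists and is the origin $o$.

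\begin{theo}
\label{FS}
If $f,g:\R^n\to[0,\infty)$ are integrable, $g$ is centered, and
\begin{equation}
\label{FScond}
f(x)g(y)\leq e^{-\langle x,y\rangle}\quad\mbox{for $x,y\in\R^n$},
\end{equation}
then $\int f\cdot\int g\leq(2\pi)^n$.
\end{theo}

K.M. Ball, K.J. B\"or\"oczky \cite{BB} proved two stability estimates in terms of the relative deficit $\varepsilon$. Up to logarithms and factors depending on $n$, their error terms are $\varepsilon^{1/(3(n+1))}$ for the Banach-Mazur distance in the Blaschke-Santal\'o inequality, and $\varepsilon^{1/6}$ in the Pr\'ekopa-Leindler inequality for even functions with $m$ log-concave. We prove the optimal forms of both. Theorem~\ref{BSstab} gives $\varepsilon^{2/(n+1)}$ for $n\geq4$, and the correct orders for $n=2,3$. It rests on Theorem~\ref{FSstab}, a stability version of Theorem~\ref{FS} in which nothing depends on the dimension. Theorem~\ref{PLstab} gives $\sqrt{n\varepsilon}$, without evenness. The work done since \cite{BB} is discussed next to these theorems. Sections~\ref{secvar} and~\ref{secPL} can be read independently of Sections~\ref{secFS} and~\ref{secBS}.

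Throughout, $c$ and $C$ are positive {\it absolute} constants whose values may change from line to line, and $A\ll B$ means $A\leq CB$. If $0<\int f<\infty$, then $\hat f=f/\int f$. We note that
\begin{equation}
\label{nested}
\|\hat f-\hat g\|_1\leq 2\ln\left(\mbox{$\int g/\int f$}\right)\quad\mbox{if $0\leq f\leq g$}.
\end{equation}
The Legendre transform of $V$ is $V^*(y)=\sup_x(\langle x,y\rangle-V(x))$. For matrices and tensors, $|\cdot|$ is the Hilbert-Schmidt norm.

\section{A dimension-free stability version of the functional Blaschke-Santal\'o inequality}
\label{secFS}

A stability version of Theorem~\ref{FS}, with an exponent of $\varepsilon$ tending to zero with the dimension, was proved by F. Barthe, K.J. B\"or\"oczky, M. Fradelizi \cite{BBF}. Let $\gamma_A$ be the centered Gaussian density with covariance matrix $A$, and let $\gamma=\gamma_I$.

\begin{theo}
\label{FSstab}
If $f$ and $g$ are as in Theorem~\ref{FS}, and
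$$
(1+\varepsilon)\int f\cdot\int g\geq(2\pi)^n
$$
for $\varepsilon>0$, then there is a positive definite matrix $A$ such that
$$
\|\hat f-\gamma_A\|_1+\|\hat g-\gamma_{A^{-1}}\|_1\ll\sqrt{\varepsilon}.
$$
\end{theo}

We use the monotonicity of the volume product along the heat flow, discovered by S. Nakamura, H. Tsuji \cite{NT}. The formula for its derivative is from D. Cordero-Erausquin, N. Gozlan, S. Nakamura, H. Tsuji \cite{CGNT}; see \cite{CFL} for functions that are not even. The link to entropy is due to M. Fathi \cite{Fat18}. A flow was used to pass from local to global dimension-free stability in J. Dolbeault {\it et al.} \cite{DEFFL}.

We identify probability measures with their densities. Let $W_1,W_2$ be the Wasserstein distances, let $H(\mu)=\int\ln(\mu/\gamma)\,d\mu$, and let $P(\mu)$ be the best constant in the Poincar\'e inequality ${\rm Var}_\mu\varphi\leq P(\mu)\int|\nabla\varphi|^2d\mu$. Thus $P(\gamma)=1$. A centered $\mu$ with covariance matrix $I$ is called isotropic. We need the following known facts.

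\begin{itemize}
\item[(a)] If $\mu$ is log-concave, then $\sqrt{P(\mu)}\ll\sup_\varphi\int|\varphi-\int\varphi\,d\mu|\,d\mu$, where $\varphi$ runs over the $1$-Lipschitz functions (E. Milman \cite{Mil}).
\item[(b)] $W_2(\nu,\mu)^2\leq2P(\mu)\int(\frac\nu\mu-1)^2d\mu$ (Y. Liu \cite{Liu}).
\item[(c)] Talagrand's inequality says that $d(\mu)=H(\mu)-\frac12W_2(\mu,\gamma)^2\geq0$. If $\mu$ is centered, then $\min\{W_1(\mu,\gamma),W_1(\mu,\gamma)^2\}\ll d(\mu)$ (D. Cordero-Erausquin \cite{Cor}). If in addition $P(\mu)\leq P$, then $H(\mu)\leq C(P)\,d(\mu)$ with $C(P)$ depending only on $P$ (D. Mikulincer \cite{Mik}).
\item[(d)] If $\nu$ is centered and $\sigma$ is a Stein kernel of $\nu$, that is, a matrix field with $\int y\varphi\,d\nu=\int\sigma\nabla\varphi\,d\nu$ for all test functions $\varphi$, then $W_2(\nu,\gamma)^2\leq\int|\sigma-I|^2d\nu$ (M. Ledoux, I. Nourdin, G. Peccati \cite{LNP}).
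\end{itemize}

The first lemma turns weak information on one member of an almost extremal pair into strong information on both.

\begin{lemma}
\label{transfer}
There are absolute constants $c_1>0$ and $C_1\geq1$ as follows. Let $\mu,\nu$ be centered log-concave probability densities with
$$
H(\mu)+H(\nu)\leq\mbox{$\frac12$}W_2(\mu,\nu)^2+\varepsilon,
$$
where $\varepsilon\geq0$, and let $w=W_2(\mu,\gamma)$. If $\varepsilon+w^2\leq c_1$, then
$$
H(\mu)+H(\nu)\leq C_1(\varepsilon+w^2)\quad\mbox{and}\quad P(\nu)\leq C_1.
$$
\end{lemma}
\proof Let $r=W_2(\nu,\gamma)$ and $d=d(\nu)$. As $W_2(\mu,\nu)\leq w+r$, we have
\begin{equation}
\label{Hd}
H(\mu)+d\leq\varepsilon+\mbox{$\frac12$}w^2+wr.
\end{equation}
Let $R=1+W_1(\nu,\gamma)$, so $R\ll1+d$ by (c). Any $1$-Lipschitz $\varphi$ satisfies $\int|\varphi-\int\varphi\,d\gamma|\,d\nu\leq R$, hence $P(\nu)\ll R^2$ by (a). Take a $W_1$-optimal coupling $(Y,G)$ of $\nu$ and $\gamma$, and condition it on the event $|Y-G|\leq2R$, which has probability at least $\frac12$. The new marginals satisfy $\nu'\leq2\nu$, $\gamma'\leq2\gamma$ and $W_2(\nu',\gamma')\leq2R$. Therefore (b) gives
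$$
r\leq W_2(\nu,\nu')+2R+W_2(\gamma',\gamma)\ll R\ll1+d.
$$
If $c_1$ is small, then (\ref{Hd}) forces $d\leq1$. Thus $P(\nu)\ll1$, and $\frac12r^2\leq H(\nu)\ll d$ by (c). Now $wr\leq\frac12d+Cw^2$, and (\ref{Hd}) completes the proof.
\proofbox

We call $e^{-V}$ regular if $V$ is smooth and $aI\leq\nabla^2V\leq bI$ for some $a,b>0$. For a regular centered probability density $\nu=e^{-U}$, let
$$
B(\nu)=\int\left(\tr(\nabla^2U)^{-1}-|y|^2\right)d\nu(y).
$$
The Stein kernel in the next proof is that of T.A. Courtade, M. Fathi, A. Pananjady \cite{CFP}.

\begin{lemma}
\label{stein}
If $\Sigma$ is the covariance matrix of such a $\nu$, and $\tilde\nu$ is the image of $\nu$ under $\Sigma^{-1/2}$, then
$$
W_2(\tilde\nu,\gamma)^2\leq\|\Sigma^{-1}\|_{\rm op}^2\,P(\nu)B(\nu).
$$
In particular $B(\nu)\geq0$.
\end{lemma}
\proof Let $Lu=\Delta u-\langle\nabla U,\nabla u\rangle$. The functions $Lu$, $u\in C_c^\infty$, are dense among the mean zero functions in $L^2(\nu)$ (see \cite{CFM}). Fix $i$, and choose $u_k\in C_c^\infty$ with $-Lu_k\to y_i$. By Bochner's formula,
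\begin{eqnarray*}
\Sigma_{ii}&=&\lim\int\left(-2y_iLu_k-(Lu_k)^2\right)d\nu\\
&=&\lim\int\left(2\partial_iu_k-\langle\nabla^2U\nabla u_k,\nabla u_k\rangle-|\nabla^2u_k|^2\right)d\nu\\
&\leq&\int((\nabla^2U)^{-1})_{ii}\,d\nu-\limsup\int|\nabla^2u_k|^2d\nu.
\end{eqnarray*}
Since $\int|\nabla u|^2d\nu\leq P(\nu)\int(Lu)^2d\nu$, the gradients $\nabla u_k$ converge in $L^2(\nu)$. Their limit is the $i$th row of a Stein kernel $\sigma$ of $\nu$, and $\int\sigma\,d\nu=\Sigma$. The Poincar\'e inequality applied to $\nabla u_k$ yields $\int|\sigma-\Sigma|^2d\nu\leq P(\nu)B(\nu)$. It remains to apply (d) to $\tilde\nu$, whose Stein kernel at $\Sigma^{-1/2}y$ is $\Sigma^{-1/2}\sigma(y)\Sigma^{-1/2}$.
\proofbox

For a regular probability density $f=e^{-V}$, let
$$
\df(f)=n\ln(2\pi)-\min_{z\in\R^n}\ln\int e^{\langle z,y\rangle-V^*(y)}dy,
$$
and let $f^\sharp$ be the probability density proportional to $e^{\langle z,y\rangle-V^*(y)}$ for the minimizing $z$. Then $f^\sharp$ is regular and centered, and $\df(f)\geq0$ by Theorem~\ref{FS}. If $f$ is replaced by its image under $x\mapsto\Phi x+x_0$, then $\df(f)$ is unchanged, and $f^\sharp$ is replaced by its image under $\Phi^{-t}$. Integrating $V(x)+V^*(y)\geq\langle x,y\rangle$ against an optimal coupling of $f$ and $f^\sharp$ gives
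\begin{equation}
\label{entropy}
H(f)+H(f^\sharp)\leq\mbox{$\frac12$}W_2(f,f^\sharp)^2+\df(f).
\end{equation}

\begin{lemma}
\label{regular}
If $f$ is regular and isotropic, and $\df(f)\leq\varepsilon\leq c$, then $H(f)+H(f^\sharp)\ll\varepsilon$.
\end{lemma}
\proof Let $f_t=f*\gamma_{tI}=e^{-V_t}$. If $aI\leq\nabla^2V\leq bI$, then $\frac a{1+at}I\leq\nabla^2V_t\leq bI$, so $f_t$ is regular. From $\partial_tV_t=\frac12(\Delta V_t-|\nabla V_t|^2)$ we get
$$
\partial_tV_t^*(y)=-(\partial_tV_t)(\nabla V_t^*(y))=\mbox{$\frac12$}\left(|y|^2-\tr(\nabla^2V_t^*(y))^{-1}\right).
$$
The bounds on the Hessians allow us to differentiate under the integral in the definition of $\df(f_t)$, where the derivative in $z$ vanishes at the minimizer. Hence
\begin{equation}
\label{flow}
\frac d{dt}\df(f_t)=-\frac12B(f_t^\sharp)\leq0.
\end{equation}
Let $\mu_t$ be the image of $f_t$ under $x\mapsto x/\sqrt{1+t}$. It is isotropic, $\df(\mu_t)\leq\varepsilon$, and $B(\mu_t^\sharp)=(1+t)B(f_t^\sharp)$. It is also the Ornstein-Uhlenbeck evolution of $f$ at time $\frac12\ln(1+t)$, so $H(\mu_t)$ decreases continuously from $H(f)$ to $0$. Along this evolution the square of the $W_2$-speed is at most the rate of decrease of $H$ (F. Otto, C. Villani \cite{OV}). Thus the Cauchy-Schwarz inequality gives
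\begin{equation}
\label{speed}
W_2(f,\mu_t)^2\leq\mbox{$\frac t2$}\,H(f).
\end{equation}

Let $t_0=1/(2C_1)$ and $\eta=\min\{c_1/3,1/(24C_1)\}$. We assume that $\varepsilon\leq\eta$, and for the moment also that $H(f)\leq\eta$. By (\ref{flow}) there is a $t\in(0,t_0]$ such that $\nu=\mu_t^\sharp$ satisfies $B(\nu)\leq4\varepsilon/t_0\ll\varepsilon$. We apply Lemma~\ref{transfer} three times, its main hypothesis being supplied by (\ref{entropy}).

First we take the pair $(\mu_t,\nu)$, where $W_2(\mu_t,\gamma)^2\leq2\eta$. We obtain $P(\nu)\leq C_1$ and $W_2(\nu,\gamma)^2\leq2H(\nu)\leq\frac14$, so the covariance matrix $\Sigma$ of $\nu$ is at least $\frac14I$. Lemma~\ref{stein} yields $W_2(\tilde\nu,\gamma)^2\ll\varepsilon$.

Next, $\tilde\nu=\tilde\mu^\sharp$ for the image $\tilde\mu$ of $\mu_t$ under $\Sigma^{1/2}$. For small $\varepsilon$, the pair $(\tilde\nu,\tilde\mu)$ gives $H(\tilde\mu)\ll\varepsilon$. As $\mu_t$ is isotropic,
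$$
H(\tilde\mu)-H(\mu_t)=\mbox{$\frac12$}(\tr\Sigma-n-\ln\det\Sigma)\geq0.
$$
Hence $W_2(\mu_t,\gamma)^2\ll\varepsilon$, and $W_2(f,\gamma)^2\leq t_0H(f)+C\varepsilon$ by (\ref{speed}).

Finally, the pair $(f,f^\sharp)$ gives $H(f)+H(f^\sharp)\leq\frac12H(f)+C\varepsilon$. We conclude that $H(f)+H(f^\sharp)\leq C_2\varepsilon$ with an absolute $C_2$, provided $H(f)\leq\eta$.

If $H(f)>\eta$, then $H(\mu_s)=\eta$ for some $s$. What we have proved applies to $\mu_s$ in place of $f$, and gives $\eta\leq C_2\varepsilon$. This is impossible for small $\varepsilon$.
\proofbox

\noindent{\it Proof of Theorem~\ref{FSstab}: }
We may assume that $\varepsilon\leq c$ and $\int g=1$. For $h=e^{-V}$ we write $h^\circ=e^{-V^*}$. The log-concave function $g^\circ\geq f$ is integrable, because $o$ is interior to the convex hull of $\{g>0\}$. By \cite{AKM} it has a Santal\'o point, that is, $h(y)=e^{\langle z,y\rangle}g^{\circ\circ}(y)$ is integrable and centered for some $z$. As $h^\circ=g^\circ(\cdot+z)$, Jensen's inequality and Theorem~\ref{FS} give
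$$
1\leq\int e^{\langle z,y\rangle}g(y)\,dy\leq\int h\leq\frac{(2\pi)^n}{\int g^\circ}\leq\frac{(2\pi)^n}{\int f}\leq1+\varepsilon.
$$
For $\chi(s)=e^s-1-s$ we have $\int\chi(\langle z,y\rangle)g(y)\,dy\leq\varepsilon$ and $|e^s-1|\ll\chi(s)+\sqrt{\chi(s)}$. It follows that $\|\hat h-g\|_1\ll\sqrt\varepsilon$. In addition, $\hat f$ is within $2\varepsilon$ of a translate of $\widehat{h^\circ}$ by (\ref{nested}), and $(1+\varepsilon)\int h\int h^\circ\geq(2\pi)^n$.

Convolving $h$ with a narrow Gaussian, multiplying by a wide one, and translating, we obtain regular centered functions $h_k\to h$. Then $h_k^\circ$ is regular, and $h_k\to h$ and $h_k^\circ\to h^\circ$ in $L^1$ by the continuity of polarity (see \cite{AKM}). For large $k$, Lemma~\ref{regular} applies to the isotropic image of $\widehat{h_k^\circ}$ with $2\varepsilon$, and $(\widehat{h_k^\circ})^\sharp=\hat h_k$. We use Pinsker's inequality $\|\mu-\gamma\|_1^2\leq2H(\mu)$. After a change of variables $x\mapsto\Phi x$, $y\mapsto\Phi^{-t}y$, and normalizing again to $\int g=1$, we have
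$$
\|g-\gamma\|_1+\|\hat f(\cdot+a)-\gamma\|_1\ll\sqrt\varepsilon\quad\mbox{for some $a\in\R^n$}.
$$
It remains to show that $|a|\ll\sqrt\varepsilon$. By (\ref{FScond}), the functions $F=\hat f(\cdot+a)/\gamma$ and $G=g/\gamma$ satisfy $F(y)G(y)\leq(1+\varepsilon)e^{-\langle a,y\rangle}$. Since $\min\{1,FG\}\geq1-|F-1|-|G-1|$, we conclude that
$$
\min\{1,|a|\}\ll\int\left(1-\min\{1,e^{-\langle a,y\rangle}\}\right)d\gamma(y)\ll\sqrt\varepsilon.\mbox{ \ $\Box$}
$$

\section{The optimal stability version of the Blaschke-Santal\'o inequality}
\label{secBS}

Let $B^n$ be the Euclidean unit ball, let $|K|$ be the volume of a convex body $K$, and let $\kappa_n=|B^n|$. The polar of $K$ with respect to $z\in{\rm int}\,K$ is denoted by $K^z$, and the Santal\'o point is the $z$ that minimizes $|K^z|$. The Blaschke-Santal\'o inequality $|K|\cdot|K^z|\leq\kappa_n^2$ holds if $z$ is the centroid or the Santal\'o point. The Banach-Mazur distance $\delta_{\rm BM}(K,B^n)$ is the logarithm of the least ratio of two homothetic ellipsoids, one inside $K$ and the other containing $K$. It is at most $\ln n$ by John's theorem.

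K.J. B\"or\"oczky \cite{Bor} bounded this distance by the power $\frac1{6n}$ of the deficit. Up to logarithms, the exponent was raised in \cite{BB} to $\frac1{3(n+1)}$, and to $\frac2{3(n+1)}$ for $o$-symmetric bodies. The planar case was studied by M.N. Ivaki \cite{Iva}. Recently K.J. B\"or\"oczky, K. Patsalos, C. Saroglou \cite{BPS} proved (i) below for $o$-symmetric bodies with a constant depending on $n$, and deduced the exponent $\frac1{n+1}$ for such bodies. Let
$$
\omega_2(\varepsilon)=\sqrt\varepsilon,\qquad
\omega_3(\varepsilon)=\sqrt{\varepsilon|\ln\varepsilon|},\qquad
\omega_n(\varepsilon)=\varepsilon^{\frac2{n+1}}\mbox{ \ for $n\geq4$}.
$$

\begin{theo}
\label{BSstab}
Let $K$ be a convex body in $\R^n$, $n\geq2$, and let $z$ be its centroid or its Santal\'o point. If
$$
(1+\varepsilon)|K|\cdot|K^z|\geq\kappa_n^2\quad\mbox{for $\varepsilon\in(0,\frac12]$},
$$
then, with absolute constants $c,C>0$,
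\begin{itemize}
\item[(i)] $|K\Delta E|\leq C\sqrt\varepsilon\,|K|$ for an ellipsoid $E$ with the same volume and centroid as $K$;
\item[(ii)] $\delta_{\rm BM}(K,B^n)\leq C\omega_n(\varepsilon)$ if $\varepsilon\leq c^n$, and $\delta_{\rm BM}(K,B^n)\leq C\omega_n(\varepsilon)\ln n$ in any case.
\end{itemize}
\end{theo}
{\bf Remark: } The same three rates were found by B. Fuglede \cite{Fug} for the isoperimetric inequality, and the last step of our proof is an interpolation of his kind.\\

Both orders in $\varepsilon$ are optimal for every $n$, even for $o$-symmetric bodies of revolution. To see this, we equip $S^{n-1}$ with the geodesic distance $d$ and the uniform probability measure. Let $u$ be an even function of small $C^2$ norm that vanishes outside two opposite caps of radius $\frac12$. Then $e^u$ is the radial function of a convex body $K$, whose support function $e^v$ satisfies
$$
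v\leq\max_{s\geq0}\left(u+|\nabla u|s+\mbox{$\frac14s^2-\frac12s^2$}\right)=u+|\nabla u|^2.
$$
By Jensen's inequality, $|K|\cdot|K^o|\geq\kappa_n^2\exp(-n\|\nabla u\|_2^2)$. On the other hand, a quadratic form is controlled by its values outside the caps, where $K$ agrees with $B^n$. Hence, up to factors depending on $n$, the distances in (i) and (ii) are at least $\|u\|_1$ and $\|u\|_\infty$. Let $\chi\geq0$ be smooth, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$, and let $\chi_j=\chi(2^js)$, where $s$ is the distance from the nearer center of the caps. As $k\to\infty$, the required examples are $u=c4^{-k}\chi_0$ for (i) and for $n=2$, $u=c4^{-k}(\chi_0+\ldots+\chi_k)$ for $n=3$, and $u=c4^{-k}\chi_k$ for $n\geq4$. Indeed, $\|\nabla u\|_2^2$ is of order $16^{-k}$, $k16^{-k}$ and $2^{-k(n+1)}$, respectively.

The factor $\ln n$ is needed for $\varepsilon=\frac12$. If $n$ is large and $l=C\sqrt{\ln n/n}$, then $K=B^n\cap[-l,l]^n$ has $|K|\geq\frac23\kappa_n$ and $|K^o|\geq\kappa_n$, while $\delta_{\rm BM}(K,B^n)=\ln\frac1l$ because of the symmetries of $K$.\\

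\noindent{\it Proof of Theorem~\ref{BSstab}: }
The hypothesis for the Santal\'o point implies the one for the centroid, so let $z=o$ be the centroid. We write $\varrho_K$, $h_K$ and $\|\cdot\|_K$ for the radial function, the support function and the gauge of $K$. The functions $f=e^{-h_K^2/2}$ and $g=e^{-\|\cdot\|_K^2/2}$ satisfy (\ref{FScond}), $g$ is centered, and $\int f\int g=(2\pi)^n|K|\cdot|K^o|/\kappa_n^2$. The radial projection of $\hat g$ to $S^{n-1}$ has density $\kappa_n\varrho_K^n/|K|$. That of a centered Gaussian has density $\kappa_n\varrho_E^n/|E|$ for an $o$-symmetric ellipsoid $E$, and we can take $|E|=|K|$. Projection does not increase the $L^1$ distance, so Theorem~\ref{FSstab} gives (i).

Turning to (ii), the second claim follows from the first and John's theorem. Thus let $\varepsilon\leq c^n$ and $E=B^n$. If $\frac34B^n\not\subset K$, then $B^n\backslash K$ contains an open ball of radius $\frac18$. If $\frac34B^n\subset K$, and $x\in K$ with $|x|=\frac32$, then $K\backslash B^n$ contains the open ball of radius $\frac18$ around $\frac34x$. For small $c$, both contradict (i). Therefore $u=\ln\varrho_K$ satisfies $a=\|u\|_\infty\leq\frac12$. As $\delta_{\rm BM}(K,B^n)\leq2a$, our task is to bound $a$.

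Let $v=\ln h_K\geq u$ on $S^{n-1}$. We have
$$
\int e^{nu}=1,\qquad\int e^{-nv}\geq1-\varepsilon,\qquad\int|e^{nu}-1|\ll\sqrt\varepsilon.
$$
In particular $\int(e^{-nu}-e^{-nv})\leq C^n\sqrt\varepsilon$, and hence
\begin{equation}
\label{L1}
\|u\|_1+\|v-u\|_1\leq C^n\sqrt\varepsilon.
\end{equation}
The tangent hyperplane at $\varrho_K(\theta)\theta$ is at distance $\varrho_K/\sqrt{1+|\nabla u|^2}\geq e^{-a}$ from $o$. Thus $|\nabla u|^2\leq e^{4a}-1\leq16a$ almost everywhere.

We join $u$ to a minorant of $v$ by the Hopf-Lax semigroup, varying an exponent at the same time as in S.G. Bobkov, I. Gentil, M. Ledoux \cite{BGL}. Let $u_0=u$, and
$$
u_t(\theta)=\max_{\eta\in S^{n-1}}\left(u(\eta)-d(\theta,\eta)^2/t\right)\quad\mbox{for $t\in(0,1]$}.
$$
This function is Lipschitz in $(t,\theta)$, it is $4\sqrt a$-Lipschitz in $\theta$, and $\partial_tu_t=\frac14|\nabla u_t|^2$ almost everywhere. The maximum is attained where $d^2\leq2a\leq1$, and there $e^{-d^2}\leq\cos d$. Consequently $u\leq u_t\leq v$. Since $u$ and $v$ have the same minimum and the same maximum, $\|u_t\|_\infty=a$ for all $t$.

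For $p=n(1-2t)$, let
$$
G(t,s)=\int_0^se^{pr}dr,\qquad F(t,s)=\int_0^se^{pr/2}dr,\qquad F_t=F(t,u_t).
$$
If $|r|\leq\frac12$ and $x=pr/2$, then $re^{pr/2}/F(t,r)=x/(1-e^{-x})\leq1+|x|\leq n$. It follows for $|s|\leq\frac12$ that
$$
-\partial_tG(t,s)=2n\int_0^sre^{pr}dr\leq n^2F(t,s)^2.
$$
Hence $\frac d{dt}G(t,u_t)\geq\frac14|\nabla F_t|^2-n^2F_t^2$. As $\int G(0,u)=0$ and $\int G(1,u_1)\leq\int G(1,v)\leq\varepsilon$, there is a $t\in[0,1]$ with
\begin{equation}
\label{energy}
\mbox{$\frac14$}\|\nabla F_t\|_2^2-n^2\|F_t\|_2^2\leq\varepsilon.
\end{equation}
The spherical harmonics of degree less than $3n$ span a space of dimension $N\leq\binom{4n}n\leq16^n$, and the orthogonal projection onto it has norm at most $\sqrt N$ from $L^1$ to $L^2$. The remaining eigenvalues of the Laplacian are at least $9n^2$, therefore
$$
\|F_t\|_2^2\leq16^n\|F_t\|_1^2+\frac{\|\nabla F_t\|_2^2}{9n^2}.
$$
The ratios $|F_t|/|u_t|$ and $|\nabla F_t|/|\nabla u_t|$ lie between $e^{-n/4}$ and $e^{n/4}$. Thus (\ref{L1}) and (\ref{energy}) yield
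\begin{equation}
\label{H1}
\|u_t\|_2^2+\|\nabla u_t\|_2^2\leq C^n\varepsilon.
\end{equation}

If $n=2$, this gives $a=\|u_t\|_\infty\ll\sqrt\varepsilon$. If $n\geq3$, we use the Sobolev inequality $\|\varphi\|_q^2\leq\|\varphi\|_2^2+\frac{q-2}{n-1}\|\nabla\varphi\|_2^2$ on $S^{n-1}$, which holds for finite $q$ with $2\leq q\leq\frac{2(n-1)}{n-3}$ (see W. Beckner \cite{Bec}). Since $|u_t|\geq a/2$ on a cap of radius $\sqrt a/8$, we deduce from (\ref{H1}) that
$$
a^2(c\sqrt a)^{2(n-1)/q}\leq q\,C^n\varepsilon.
$$
For $n\geq4$, the choice $q=\frac{2(n-1)}{n-3}$ gives $a^{(n+1)/2}\leq C^n\varepsilon$, that is, $a\ll\varepsilon^{2/(n+1)}$. For $n=3$ we may assume that $a\geq\varepsilon$, and then $q=2|\ln\varepsilon|$ gives $a^2\ll\varepsilon|\ln\varepsilon|$.
\proofbox

\section{A variance inequality of logarithmic Brunn-Minkowski type}
\label{secvar}

The logarithmic Brunn-Minkowski inequality was conjectured by K.J. B\"or\"oczky, E. Lutwak, D. Yang, G. Zhang \cite{BLYZ}. A proof for $o$-symmetric bodies appeared in \cite{OAI}; see Y. Liu, Q. Sun, G. Xiong \cite{LSX} for the centered version. We need an infinitesimal inequality of this type for functions without symmetry, and we prove it in full. No priority over these papers is claimed for the inequality, or for the idea of a Bochner-type computation in the coordinates of the moment map. The calculus in these coordinates is that of B. Klartag \cite{Kla} and M. Fathi \cite{Fat19}.

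\begin{theo}
\label{variance}
Let $e^{-V}$ be a probability density on $\R^N$ with expectation $\E$, where $V=\ell+\sum_{j=1}^kE_j$, $\ell$ is affine, and each $E_j$ is the exponential of a non-constant affine function. If $m_j=\E E_j$ and $\alpha\in\R^k$, then
$$
\min_{l\ {\rm affine}}\E\Big(\sum_j\alpha_jE_j-l\Big)^2\leq
\sum_j\alpha_j^2m_j-\frac{\big(\sum_j|\alpha_j|m_j\big)^2}{N+\sum_jm_j}.
$$
\end{theo}

To prepare the proof, let $e^{-V}$ be any centered probability density on $\R^N$ with $V$ smooth and $\nabla^2V\geq\kappa I$ for some $\kappa>0$. By D. Cordero-Erausquin, B. Klartag \cite{CK}, there is a convex $\psi$ such that $\nabla\psi$ pushes $e^{-\psi(y)}dy$ forward to $e^{-V(x)}dx$. It satisfies $\nabla^2\psi\leq\kappa^{-1}I$ (see \cite{Kla} and \cite{Fat19}). By Caffarelli's regularity theory (see \cite{CF}), $x=\nabla\psi(y)$ is a smooth diffeomorphism of $\R^N$, and
\begin{equation}
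\label{MA}
\ln\det\tau=V(x)-\psi(y)\quad\mbox{for $\tau=\nabla^2\psi(y)$}.
\end{equation}

We regard every function as a function of either $x$ or $y$, and sum over repeated indices. From now on $\nabla$ and $\partial_i$ refer to $x$, while $D_i=\partial/\partial y_i=\tau_{ik}\partial_k$. The tensor $T_{ijk}=D_k\tau_{ij}$ is symmetric. With respect to $\E$, the adjoint of $D_i$ is $D_i^*=x_i-D_i$, and
\begin{equation}
\label{comm}
D_iD_j^*=D_j^*D_i+\tau_{ij}.
\end{equation}
Let $Lu=-D_i^*\partial_iu$, so that $\E\,gLu=-\E\langle\tau\nabla g,\nabla u\rangle$ if $g$ or $u$ has compact support. Applying $D_i$ to (\ref{MA}) gives
$$
\partial_a\tau_{ai}=\tr(\tau^{-1}D_i\tau)=\tau_{ia}\partial_aV-x_i,
$$
which shows that $L=(\tau^{-1})_{ab}D_aD_b-(\partial_aV)D_a$. Applying $D_j$ as well, we obtain
\begin{equation}
\label{Ltau}
(\tau\nabla^2V\tau)_{ij}=L\tau_{ij}+\tau_{ij}-\tr(\tau^{-1}D_i\tau\,\tau^{-1}D_j\tau).
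\end{equation}

\begin{lemma}
\label{bochner}
For $u\in C_c^\infty(\R^N)$, let $H=\nabla^2u$, $F=Lu+u$, $v=\tau\nabla F$ and $\xi=LF$. Then
\begin{eqnarray}
\label{dual}
\E\,g\xi&=&-\E\langle\nabla g,v\rangle\;=\;\E\tr(\nabla^2g\,\tau H\tau)\quad\mbox{for smooth $g$},\\
\label{key}
\E\,\xi^2&\geq&\E\langle\nabla^2V\,v,v\rangle+\E\tr(\nabla^2V\,\tau H\tau H\tau).
\end{eqnarray}
In $L^2(e^{-V})$, every function orthogonal to the affine functions is a limit of such functions $\xi$.
\end{lemma}
\proof Let $M=\tau H$, that is, $M_{ia}=D_i\partial_au$. By (\ref{comm}),
$$
v_i=D_iF=-D_iD_a^*\partial_au+D_iu=-D_a^*M_{ia}.
$$
Hence $\E\,g\xi=-\E\,(\partial_ig)v_i=\E\,(D_a\partial_ig)M_{ia}$, which is (\ref{dual}). In particular $\xi={\rm div}\,v-\langle\nabla V,v\rangle$, and the usual two integrations by parts give
$$
\E\,\xi^2=\E\langle\nabla^2V\,v,v\rangle+\E\,\partial_jv_i\,\partial_iv_j.
$$
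For (\ref{key}), we show that the last term is at least $Q=\E\tr(\nabla^2V\,\tau H\tau H\tau)$.

Consider the symmetric tensors $A_{ij}=D_jv_i=D_iD_jF$ and $S_{ijk}=\partial_kH_{ij}$. Using (\ref{comm}) again,
\begin{eqnarray}
\nonumber
-\E\,A_{ij}H_{ij}&=&-\E\,v_iD_j^*H_{ij}\;=\;\E\,M_{ia}D_aD_j^*H_{ij}\\
\label{AH}
&=&\E\left[M_{ia}\tau_{aj}H_{ij}+(D_jM_{ia})(D_aH_{ij})\right].
\end{eqnarray}
Multiplying (\ref{Ltau}) by $R_{ij}$ for $R=H\tau H$, and integrating, we have
\begin{equation}
\label{Q}
Q=\E\left[\tau_{ij}R_{ij}-T_{ijk}\partial_kR_{ij}-\tr(\tau^{-1}D_i\tau\,\tau^{-1}D_j\tau)R_{ij}\right].
\end{equation}
Let $X$ and $Y$ denote the expressions in brackets in (\ref{AH}) and (\ref{Q}). These, as well as $A_{ij}H_{ij}$ and $\partial_jv_i\,\partial_iv_j$, are invariant under the linear changes of variables $x\mapsto\Phi x$, $y\mapsto\Phi^{-t}y$. To evaluate them at a given point, we may therefore assume that at this point $\tau=I$, and $H$ is diagonal with entries $h_i$. Then $\partial_jv_i\,\partial_iv_j=|A|^2$, and
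\begin{eqnarray*}
X&=&|H|^2+\sum_{i,j,k}\left(S_{ijk}^2+h_iT_{ijk}S_{ijk}\right),\\
Y&=&|H|^2-\sum_{i,j,k}\left(2h_iT_{ijk}S_{ijk}+(h_ih_j+h_i^2)T_{ijk}^2\right).
\end{eqnarray*}
By the symmetry of $S$ and $T$,
$$
\partial_jv_i\,\partial_iv_j+2(A_{ij}H_{ij}+X)-Y=|A+H|^2+\frac12\sum_{i,j,k}\left(2S_{ijk}+(h_i+h_j)T_{ijk}\right)^2.
$$
Thus the left hand side is non-negative everywhere. Its expectation is $\E\,\partial_jv_i\,\partial_iv_j-Q$ by (\ref{AH}) and (\ref{Q}), which proves (\ref{key}).

The operator $L$ is the weighted Laplacian of the Riemannian metric $\tau^{-1}\geq\kappa I$, which is complete. By P.R. Chernoff \cite{Che}, all powers of the weighted Laplacian of a complete manifold are essentially self-adjoint on $C_c^\infty$. Hence the same holds for $L^2+L$. So if $\zeta\in L^2(e^{-V})$ is orthogonal to every $\xi$, then there are $u_r\in C_c^\infty$ with $u_r\to\zeta$ and $\xi_r=(L^2+L)u_r\to0$. Taking $g=u_r$ in (\ref{dual}) gives $\E\tr((\tau\nabla^2u_r)^2)=\E\,u_r\xi_r\to0$. Therefore $\nabla^2\zeta=0$ in the sense of distributions, and $\zeta$ is affine.
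\proofbox

\noindent{\it Proof of Theorem~\ref{variance}: }
We add $\kappa|x|^2/2$ to $V$, normalize, and move the barycenter to $o$. By dominated convergence as $\kappa\to0$, it is enough to prove the inequality for this density. Let $\nabla E_j=E_jw_j$, so that $\nabla^2V\geq\sum_jE_j\,w_j\otimes w_j$, and let $b_j=\E\,E_j\langle\tau w_j,w_j\rangle>0$ (there is no summation over $j$ unless indicated). As $\tau$ is bounded and the density has Gaussian decay, we may integrate by parts to get
$$
\sum_jb_j\leq\E\,D_i\partial_iV=\E\,x_i\partial_iV=N.
$$
For $\xi$ as in Lemma~\ref{bochner}, (\ref{dual}) gives two expressions for $c_j=\E\,E_j\xi$, namely
$$
c_j=-\E\,E_j\langle w_j,v\rangle=\E\,E_j\langle\tau H\tau w_j,w_j\rangle.
$$
By the Cauchy-Schwarz inequality,
$$
c_j^2\leq m_j\,\E\,E_j\langle w_j,v\rangle^2\quad\mbox{and}\quad
c_j^2\leq b_j\,\E\,E_j\langle\tau H\tau H\tau w_j,w_j\rangle.
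$$
Hence (\ref{key}) yields $\sum_jc_j^2(m_j^{-1}+b_j^{-1})\leq\E\,\xi^2$, and in turn
$$
\Big(\E\,\xi\sum_j\alpha_jE_j\Big)^2\leq\E\,\xi^2\cdot\sum_j\frac{\alpha_j^2m_jb_j}{m_j+b_j}.
$$
We let $\xi$ tend to the component of $\sum_j\alpha_jE_j$ orthogonal to the affine functions. It follows that the minimum in the theorem is at most
$$
\sum_j\alpha_j^2m_j-\sum_j\frac{\alpha_j^2m_j^2}{m_j+b_j}\leq
\sum_j\alpha_j^2m_j-\frac{\big(\sum_j|\alpha_j|m_j\big)^2}{\sum_j(m_j+b_j)}.\mbox{ \ $\Box$}
$$

\section{Pr\'ekopa-Leindler inequality with the optimal dependence on the dimension}
\label{secPL}

The evenness assumption of \cite{BB} was removed by K.J. B\"or\"oczky, A. De \cite{BD}, with the exponent $\frac1{19}$. The optimal exponent $\frac12$ is due to A. Figalli, P. van Hintum, M. Tiba \cite{FHT}, for arbitrary functions. If one of $f$ and $g$ is log-concave, their error term is $n^{O(n)}\sqrt{\varepsilon/(\lambda(1-\lambda))}$, and J.M. Machado, J.P.G. Ramos \cite{MR} lowered the first factor to $e^{O(n)}$. We show that its true order is $\sqrt n$ if, as in \cite{BB} and \cite{BD}, the function $m$ is log-concave.

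\begin{theo}
\label{PLstab}
Let $\lambda\in(0,1)$, and let $m,f,g:\R^n\to[0,\infty)$ have finite positive integrals and satisfy (\ref{PLcond}). If $m$ is log-concave, and
$$
\int m\leq(1+\varepsilon)\left(\int f\right)^{1-\lambda}\left(\int g\right)^\lambda
$$
for $\varepsilon>0$, then there is a $b\in\R^n$ such that
\begin{eqnarray*}
\int|\hat f(x+\lambda b)-\hat m(x)|\,dx&\ll&\sqrt{\frac{n\varepsilon}{\lambda(1-\lambda)}},\\
\int|\hat g(x-(1-\lambda)b)-\hat m(x)|\,dx&\ll&\sqrt{\frac{n\varepsilon}{\lambda(1-\lambda)}}.
\end{eqnarray*}
\end{theo}
{\bf Remark: } If the functions are even, then $b=o$ can be taken. Indeed, in this case $-b$ works as well as $b$, and $m\geq\min\{m(\cdot+y),m(\cdot-y)\}$ for any $y$. The theorem also holds if $f$ and $g$ are log-concave instead of $m$, as the smallest function satisfying (\ref{PLcond}) is then log-concave. Our method does not reach the more general functions allowed in \cite{FHT} and \cite{MR}.\\

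The estimate is optimal in $n$, $\varepsilon$ and $\lambda$ simultaneously. Let $f$, $g$, $m$ be the indicator functions of the $o$-symmetric coordinate cubes of edge lengths $1$, $1+s$, $1+\lambda s$. As $s\to0^+$, we have $\varepsilon\sim\frac12n\lambda(1-\lambda)s^2$, while the least $L^1$ distance between translates of $\hat f$ and $\hat g$ is asymptotically $2ns$.

That inequalities of logarithmic Brunn-Minkowski type lead to stability estimates was observed, for $o$-symmetric convex bodies, by A.V. Kolesnikov, E. Milman \cite{KM}. We first work in a finite dimensional family of functions. Fix $q\geq1$, and $u_1,\ldots,u_k\in\R^n$ whose convex hull contains $o$ in its interior. For $a\in\R^k$, let
$$
f_a(x)=\Big(\sum_je^{q(\langle u_j,x\rangle-a_j)}\Big)^{-1/q}\quad\mbox{and}\quad\Psi(a)=\ln\int f_a.
$$
The function $f_a$ increases with each $a_j$. If $\tilde\alpha_j=\alpha_j+\langle u_j,b\rangle+\beta$ for some $b\in\R^n$ and $\beta\in\R$, then
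\begin{equation}
\label{shift}
f_{a+r\tilde\alpha}(x)=e^{r\beta}f_{a+r\alpha}(x-rb)\quad\mbox{for $r\in\R$}.
\end{equation}

\begin{lemma}
\label{hessian}
For any $a,\alpha\in\R^k$, one can choose $b$ and $\beta$ such that
$$
\Big(\sum_j|\tilde\alpha_j|\,\partial_j\Psi(a)\Big)^2\leq-(n+2)\langle\nabla^2\Psi(a)\alpha,\alpha\rangle.
$$
In particular $\Psi$ is concave.
\end{lemma}
\proof For $(x,s)\in\R^{n+1}$, let $E_j=e^{q(\langle u_j,x\rangle-s-a_j)}$ and $V=s+\sum_jE_j$. Then $\int_\R e^{-V}ds=\Gamma(1+\frac1q)f_a(x)$, so $\Psi(a)$ and $\ln\int e^{-V}$ differ by a constant. Let $\E$ refer to the probability density proportional to $e^{-V}$, and let $m_j=\E E_j$. From $\E\,\partial_sV=0$ we get $\sum_jm_j=1/q\leq1$. Differentiation and (\ref{shift}) give $\partial_j\Psi=qm_j$, and
$$
\langle\nabla^2\Psi\,\alpha,\alpha\rangle=\langle\nabla^2\Psi\,\tilde\alpha,\tilde\alpha\rangle
=q^2\Big({\rm Var}\sum_j\tilde\alpha_jE_j-\sum_j\tilde\alpha_j^2m_j\Big).
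$$
Now
$$
q\sum_j(\tilde\alpha_j-\alpha_j)E_j=\langle b,\nabla_xV\rangle-\beta\,\partial_sV+\beta,
$$
and the covariances of the partial derivatives of $V$ with the coordinate functions form the identity matrix. Hence $b$ and $\beta$ can be chosen so that $\sum_j\tilde\alpha_jE_j$ is uncorrelated with every linear function. Its variance is then the minimum in Theorem~\ref{variance}, which we apply with $N=n+1$.
\proofbox

\begin{lemma}
\label{segment}
Let $a(r)=a(0)+r\alpha$, and assume that
$$
\varphi(r)=\Psi(a(r))-(1-r)\Psi(a(0))-r\Psi(a(1))\leq\delta\quad\mbox{for $r\in[0,1]$}.
$$
Then there is a $b\in\R^n$ such that the functions $\hat f_{a(r)}(\cdot-rb)$, $r\in[0,1]$, are within $C\sqrt{n\delta}$ of each other in $L^1$.
\end{lemma}
\proof We may assume that $\delta\leq1$. As $\varphi$ is concave and vanishes at $0$ and $1$, we have $\varphi\geq0$, and $|\varphi'|\leq3\delta$ on $[\frac13,\frac23]$. Thus $-\varphi''(t)\leq18\delta$ for some $t\in[\frac13,\frac23]$. Lemma~\ref{hessian} at $a=a(t)$ provides $b$ and $\beta$ with
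$$
\rho=\sum_j|\tilde\alpha_j|\,\partial_j\Psi(a)\leq\sqrt{18(n+2)\delta}.
$$
Let $\tilde a(r)=a+(r-t)\tilde\alpha$ and $a^+_j=a_j+|\tilde\alpha_j|$. Then $f_{\tilde a(r)}\leq f_{a^+}$ for $r\in[0,1]$, and $\Psi(a^+)\leq\Psi(a)+\rho$ by concavity. According to (\ref{shift}), $\Psi(\tilde a(r))-\varphi(r)$ is affine in $r$, therefore
\begin{eqnarray*}
\Psi(\tilde a(r))&=&\Psi(a)+(r-t)\langle\nabla\Psi(a),\tilde\alpha\rangle+\varphi(r)-\varphi(t)-(r-t)\varphi'(t)\\
&\geq&\Psi(a)-\rho-3\delta.
\end{eqnarray*}
By (\ref{nested}), each $\hat f_{\tilde a(r)}=\hat f_{a(r)}(\cdot-(r-t)b)$ is within $4\rho+6\delta$ of $\hat f_{a^+}$.
\proofbox

\noindent{\it Proof of Theorem~\ref{PLstab}: }
We may assume that $\int f=\int g=1$, and that $\delta=\varepsilon/(\lambda(1-\lambda))\leq1$. Choose bounded functions $e^{-U_0}\leq f$ and $e^{-U_1}\leq g$ of bounded support whose integrals are at least $e^{-\varepsilon}$. Then $U_0^*$ and $U_1^*$ are finite convex functions. For $r\in[0,1]$, let
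$$
h_r=\exp\left(-((1-r)U_0^*+rU_1^*)^*\right).
$$
Clearly $h_0\geq e^{-U_0}$ and $h_1\geq e^{-U_1}$. If $m=e^{-W}$, then (\ref{PLcond}) yields $W^*\geq(1-\lambda)U_0^*+\lambda U_1^*$. Since $W$ is convex, $h_\lambda\leq e^{-W^{**}}=m$ almost everywhere.

Let $u_1,u_2,\ldots$ be a dense sequence in $\R^n$ that starts with the vertices of a simplex containing $o$ in its interior. For $k>n$, we consider the family $f_a$ given by $u_1,\ldots,u_k$ and $q=k$, and set $a_j(r)=(1-r)U_0^*(u_j)+rU_1^*(u_j)$. Since
$$
0\leq-\ln f_{a(r)}(x)-\max_{j\leq k}\left(\langle u_j,x\rangle-a_j(r)\right)\leq\frac{\ln k}k,
$$
dominated convergence shows that $f_{a(r)}\to h_r$ in $L^1$ as $k\to\infty$. In particular $J(r)=\ln\int h_r$ is concave. We know that $J(0),J(1)\geq-\varepsilon$ and $J(\lambda)\leq\ln\int m\leq\varepsilon$. Hence $J(\lambda)\geq-\varepsilon$ and $J(0),J(1)\leq2\delta$.

Now fix a large $k$. By (\ref{nested}), the functions $\hat f$, $\hat m$ and $\hat g$ are within $C\delta$ of $\hat f_{a(0)}$, $\hat f_{a(\lambda)}$ and $\hat f_{a(1)}$, respectively. The concave function $\varphi$ of Lemma~\ref{segment} satisfies $\varphi(\lambda)\leq3\varepsilon$, and thus $\varphi\leq3\delta$ on $[0,1]$. That lemma for $r=0,\lambda,1$ completes the proof.
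\proofbox

For convex bodies $K$ and $M$, let $K_1$ and $M_1$ be their dilates of volume one, and let
$$
A(K,M)=\min_{x\in\R^n}|K_1\Delta(x+M_1)|,\qquad
\sigma=\max\left\{\frac{|K|}{|M|},\frac{|M|}{|K|}\right\}.
$$
A. Figalli, F. Maggi, A. Pratelli \cite{FMP} proved the following with a higher power of $n$. The power was lowered by A. Segal \cite{Seg}, by G. Harutyunyan \cite{Har}, and in \cite{KM}. Boxes show that it cannot be less than $2$, which is the value conjectured in \cite{Har}.

\begin{coro}
There is an absolute constant $c>0$ such that any convex bodies $K$ and $M$ in $\R^n$ satisfy
$$
|K+M|^{\frac1n}\geq\left(|K|^{\frac1n}+|M|^{\frac1n}\right)
\left[1+\frac{c}{n^2\sigma^{\frac1n}}\cdot A(K,M)^2\right].
$$
\end{coro}
\proof Let $\lambda=|M|^{\frac1n}/(|K|^{\frac1n}+|M|^{\frac1n})$, so that $\lambda(1-\lambda)\geq\frac14\sigma^{-\frac1n}$. If $|(1-\lambda)K_1+\lambda M_1|=1+\varepsilon$, then $|K+M|^{\frac1n}=(|K|^{\frac1n}+|M|^{\frac1n})(1+\varepsilon)^{\frac1n}$. Theorem~\ref{PLstab} for indicator functions gives $\varepsilon\geq c\lambda(1-\lambda)A(K,M)^2/n$. It remains to use $(1+s)^{\frac1n}\geq1+\frac s{2n}$ for $s\in[0,1]$.
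\proofbox

\end{document}
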